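\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{proof}{\par\noindent{\bf Proof:} }{\hfill{\bf Q.E.D.}\par\medskip}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathsf A}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}

\begin{document}
\title{The deformation quantization of super-Poisson brackets with optimal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For real analytic data, the $t$-th coefficient of Bordemann's star-product for the Rothstein bracket is shown to be $O(C^t\,t!)$, so that the product converges after a Borel transformation. For data of Gevrey class $s$ the bound is $C^t\,t!^{2s-1}$, and no natural star-product does better. We attain the same bounds for every even super-Poisson bracket, degenerate or not.\\
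In the analytic case we then prove Kontsevich's classification with these bounds imposed on brackets, star-products and equivalences alike. Finally, every complex Poisson supermanifold, split or not, is quantized by an algebroid of analytic symbols.
\end{abstract}

\section*{Introduction}

A star-product \cite{BFFLS} is a power series in a parameter $\la$, and the general existence theorems are silent about the size of its coefficients. This is true of the theorem of Bordemann \cite{Bor} from which we start. He considers a symplectic manifold $(M,\omega)$ and a vector bundle $E$ with a nondegenerate fibre metric $q$ and a metric connection. By adapting Fedosov's recursion \cite{Fed} he obtains an even, unital, associative product
\[
\phi*\psi=\sum_{t\ge0}\la^tB_t(\phi,\psi)
\]
on the formal series of sections of $\mathbb C\Lambda E^*$. The $B_t$ are bidifferential, $B_0$ is the wedge product, and the supercommutator begins with $i\la$ times Rothstein's bracket \cite{Rot}. We use the word star-product in the same sense for any even super-Poisson bracket.

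The formal theory has since been completed. There are Fedosov constructions on general symplectic supermanifolds \cite{Ber,Ama}. Cattaneo and Felder \cite{CF} have extended Kontsevich's formality theorem \cite{Kon}, which gives existence and classification for all brackets, to the graded case. Complex and algebraic Poisson manifolds are formally quantized by algebroids \cite{Kon2,CH,Yek}.

Bounds are known in far fewer cases. The growth $C^tt!$ is that of the analytic symbols of Boutet de Monvel and Kr\'ee \cite{BK}; see \cite{GGS} for the Moyal product. Kashiwara \cite{Kas} and Polesello and Schapira \cite{PS} glue these symbols on complex contact and symplectic manifolds, using Darboux charts. The same growth holds for Berezin--Toeplitz quantization of analytic K\"ahler manifolds \cite{RSV,Del,Cha}. For convergence on special subalgebras see the survey \cite{Wal}. To my knowledge the bound has been proved neither for Fedosov's recursion nor for general Poisson manifolds, even without odd variables.

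Let $s\ge1$. In a chart of a supermanifold, at a point $o$, put
\[
|\phi|_{o,\rho}:=\sup_\alpha\frac{|\p^\alpha\phi(o)|}{\rho^{|\alpha|}\,|\alpha|!^s}.
\]
The function $\phi$ is of (Gevrey) \emph{class $s$} if on each compact set this is bounded for some $\rho$. Class $1$ means analytic. A star-product is \emph{natural} if $B_t$ has order at most $t$ in each argument \cite{GR}. We say that it is \emph{of class $s$} if it is natural and if, for every compact set $K$ in a chart and every $\rho$, there is $C$ with
\begin{equation}\label{main}
|\p^\alpha B_t(\phi,\psi)(o)|\le C^{1+t+|\alpha|}\;t!^{2s-1}\,|\alpha|!^s\;|\phi|_{o,\rho}\,|\psi|_{o,\rho}\qquad(o\in K)
\end{equation}
for all $t,\alpha,\phi,\psi$. Star-products of class $1$ are called \emph{analytic}.

The results are arranged as follows. In Section 1 we show that Bordemann's star-product is of class $s$ whenever its data are (Theorem \ref{rothstein}), and that the exponent $2s-1$ cannot be lowered (Theorem \ref{sharp}). Section 2 gives a star-product of class $s$ for every bracket of class $s$ (Theorem \ref{poisson}). Section 3 classifies the analytic star-products up to analytic equivalence (Theorem \ref{class}). Section 4 treats arbitrary complex supermanifolds (Theorem \ref{stack}).

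The formal constructions are those of \cite{Fed,Bor,Kon} and of Cattaneo, Felder and Tomassini \cite{CFT}. Our norm is a variant of the formal norm of \cite{BK}. The main observation is that it can be read as majorization by a solution of the heat equation, and that it is then submultiplicative for the whole sum over Kontsevich's graphs.

\medskip\noindent{\bf Notation}: Functions are complex valued, and Koszul signs are suppressed. Derivatives may be odd, and evaluation at a point sets the odd coordinates to zero. The case $s=1$ includes complex supermanifolds, with holomorphic derivatives. For power series in a variable $u$, the relation $V\ll W$ is coefficientwise inequality and $W'=dW/du$. The letter $c$ denotes constants depending only on the number of variables.

\section{Growth of the star-product for the Rothstein bracket}

\subsection{Majorants solving the heat equation}

We work in a chart. To each base coordinate $x^a$ belongs a fibre variable $y^a$ of the same parity. There may be additional base variables and additional fibre variables. Let $\W$ be the space of series $w=\sum\la^kw_k$, where $w_k$ is a formal series in the fibre variables with functions on the base as coefficients. On $\W$-valued forms put $\delta=dx^a\p_{y^a}$. On terms of degree $j$ in the $y^a$ and $l$ in the $dx^a$ put $\delta^{-1}=(j+l)^{-1}y^a\iota_a$ if $l>0$, and $\delta^{-1}=0$ if $l=0$. If $\sigma$ sets $y^a=dx^a=0$, then
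\begin{equation}\label{hodge}
1=\sigma+\delta\delta^{-1}+\delta^{-1}\delta .
\end{equation}
Fix a point $o$ and a number $0<\ka\le1$. With $\p_x$ and $\p_y$ running over all base and all fibre derivatives, define
\[
\N(w):=\sum_{N\ge0}u^N\max_{2k+|\alpha|+|\beta|=N}\ \frac{k!}{N!}\,\ka^{4k+|\beta|}\,\big|\p_x^\alpha\p_y^\beta w_k(o,0)\big| .
\]
For tuples the maximum also runs over the entries, and for forms over the components $\iota_{a_1}\cdots\iota_{a_l}w$.

\begin{lemma}\label{key}
The map $\N$ is subadditive and has the following properties.
\begin{enumerate}
\item $\N(y^a)=\ka u$, \ $\N(\sigma w)\ll\N(w)$, \ $\N(\p_xw)\ll\N(w)'$, \ $\N(\p_yw)\ll\ka^{-1}\N(w)'$.
\item $\N(\delta^{-1}w)\ll\ka\int_0^u\N(w)$. In particular, $\N(w)\ll VW'$ implies $\N(\delta^{-1}w)\ll\ka VW$.
\item Let $w_1,\dots,w_p\in\W$, and let $2n$ first order fibre derivatives be given. For a map $f:\{1,\dots,2n\}\to\{1,\dots,p\}$ apply the $j$-th derivative to $w_{f(j)}$, for all $j$, and let $w_f$ be the product of the $p$ results. Let $|e_f|\le1$, and $e_f=0$ if $f$ takes some value more than $n$ times. Then
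\[
\N\Big(\frac{\la^n}{n!}\sum_fe_fw_f\Big)\ll(9\ka^2)^n\,\N(w_1)\cdots\N(w_p).
\]
In particular $\N(w_1w_2)\ll\N(w_1)\N(w_2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. This is immediate from the definition.

2. A derivative of $\delta^{-1}w$ at $y=0$ is a sum of $j+1$ derivatives of components of $w$, each with one fibre derivative less, divided by $j+l\ge j+1$.

3. The substitution $y\to\ka y$, $\la\to\ka^4\la$ produces the factor $\ka^{2n}$ and reduces us to $\ka=1$. Then $\N(w)\ll W$ says precisely that the Taylor series of $w$ at $(o,0)$ is majorized coefficientwise by
\[
e^{\la\p_u^2}W(u),\qquad u=\text{the sum of all the variables, centred at }(o,0).
\]
In the majorant the odd variables are treated as commuting ones. Majorization is compatible with products and derivatives. Put $W_a=\N(w_a)$ and $\p_a=\p/\p u_a$. Our sum is majorized by
\[
\frac{\la^n}{n!}\,Q\;e^{\la\sum\p_a^2}\prod_aW_a(u_a)\Big|_{u_a=u},\qquad Q=\sum_f\p_{f(1)}\cdots\p_{f(2n)},
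\]
where $f$ runs over the maps whose multiplicities $d_a=|f^{-1}(a)|$ are all at most $n$.

We claim that $Q\ll9^n(\sum_{a\ne b}\p_a\p_b)^n$. Fix $(d_a)$ and divide the indices into three classes: the longest initial segment of total multiplicity at most $n$, the next index, and the rest. The three totals $n_1,n_2,n_3$ are at most $n$. The maps with multiplicities $(d_a)$ are equally distributed over at most $3^{2n}$ patterns of classes. One pattern consists of $n-n_3$ consecutive pairs $(1,2)$, then $n-n_2$ pairs $(1,3)$, then $n-n_1$ pairs $(2,3)$. All maps with this pattern satisfy $f(2j-1)\ne f(2j)$ for every $j$. This proves the claim.

Finally,
\[
\frac{\la^n}{n!}\Big(\sum_{a\ne b}\p_a\p_b\Big)^ne^{\la\sum\p_a^2}\ll e^{\la(\sum\p_a)^2},
\]
and $\sum\p_a$ becomes $\p_u$ on the diagonal $u_a=u$.
\end{proof}

Here is how we pass from series to numbers. Suppose we are given finitely many functions of class $s$, the \emph{data}, and a compact set $K$. For $C_0,\rho\ge1$ large enough, each datum $w$ satisfies
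\[
\N(w)\ll A:=C_0\sum_N\rho^NN!^{s-1}u^N\qquad(o\in K,\ 0<\ka\le1).
\]
Note that $1\ll A$ and $uA\ll A$. For $L\ge1$ and $W=\sum W_Nu^N$ put
\[
[W]:=\sum_{N\le L}W_N\,(4\rho L^{s-1})^{-N}.
\]
On series with nonnegative coefficients this is monotone and submultiplicative. Moreover $[A]\le2C_0$ and $[uA']\le C_0$, independently of $L$. For $s=1$ we may let $L\to\infty$, and then $[W]=W(1/(4\rho))$.

\subsection{The Fedosov recursion}

We recall the construction of \cite[Section 1]{Bor}. It uses a torsion-free symplectic connection $\nabla^M$ and a metric connection $\nabla^E$. The $x^a$ are coordinates on $M$, and a local basis $\theta$ of $E^*$ provides additional odd fibre variables. Let $\p_a$ run over all fibre derivatives, and let $\eta^{ab}$ be the direct sum of the Poisson tensor of $\omega$ and of $q^{-1}$. The fibrewise product is
\[
v\circ w=\sum_n\frac{(i\la/2)^n}{n!}\,\eta^{a_1b_1}\cdots\eta^{a_nb_n}\,(\p_{a_1}\cdots\p_{a_n}v)(\p_{b_1}\cdots\p_{b_n}w).
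\]
The covariant derivative $\nabla$ is $d$ plus a one-form with values in linear vector fields on the fibre. Its curvature is represented by a two-form $R$ which is quadratic in the fibre variables. The equations
\[
r=\delta^{-1}\Big(R+\nabla r+\frac i{2\la}[r,r]\Big),\qquad
\tau\phi=\phi+\delta^{-1}\Big(\nabla+\frac i\la\ad\,r\Big)\tau\phi
\]
are solved by iteration from zero, each coefficient becoming stationary. Bordemann's theorem states that $\phi*\psi=\sigma(\tau\phi\circ\tau\psi)$ is a star-product for the Rothstein bracket.

\begin{theorem}\label{rothstein}
If $M,E,\omega,q,\nabla^M,\nabla^E$ are of class $s$, then this star-product is of class $s$.
\end{theorem}
\begin{proof}
The data are the coefficients of $\eta$, $\nabla$ and $R$. Put $H=\sum_n(c\ka^2A)^n$, $V=\N(v)$ and $W=\N(w)$. Lemma \ref{key} gives
\begin{align*}
\N(v\circ w)&\ll cHVW,&\N(\la^{-1}[v,w])&\ll c\ka^{-2}AHV'W',\\
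\N(\nabla w)&\ll cAW',&\N(R)&\ll c\ka^2A.
\end{align*}
For the commutator, the term $n=0$ is absent, and part 3 is applied to $\p_{a_1}v$, $\p_{b_1}w$ with $n-1$ in place of $n$. Hence $Y:=\ka^{-2}\N(r)'$ satisfies
\[
Y\ll c\ka A(1+Y+HY^2),
\]
and the same inequality relates each iterate to its predecessor. Choose $\ka$ small, depending only on $C_0$ and $c$. Then $[H]\le2$, and $[Y]\le1$ by induction over the iterates.

The operator $S=\delta^{-1}(\nabla+\frac i\la\ad\,r)$ satisfies $\N(Sw)\ll\Theta W$ with $\Theta=c\ka A(1+HY)$. We may assume $[\Theta]\le1/2$. Since $\tau=\sum S^j$, we get $[\N(\tau\phi)]\le2[\N(\phi)]\le4|\phi|_{o,\rho}$, and therefore
\[
[\N(\phi*\psi)]\le c\,|\phi|_{o,\rho}|\psi|_{o,\rho}\qquad\text{for every }L .
\]
Take $L=2t+|\alpha|$ and keep the term $N=L$. This gives
\[
|\p^\alpha B_t(\phi,\psi)(o)|\le c\,\ka^{-2L}(4\rho L^{s-1})^L\,\frac{L!}{t!}\,|\phi|_{o,\rho}|\psi|_{o,\rho}.
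\]
Now (\ref{main}) follows from $L^L\le e^LL!$ and $L!\le3^Lt!^2|\alpha|!$. We have proved it for all large $\rho$, which suffices.

It remains to show naturality. Say that a linear map from sections to $\W$-valued forms has \emph{weight} $j$ if its coefficient of $\la^ky^\beta$ is a differential operator in $(x,\theta)$ of order at most $k+|\beta|-j$. Composition with $\delta^{-1}$ raises the weight by one. Composition with $\nabla$ or $\la^{-1}\ad\,r$ lowers it by at most one. Left or right $\circ$-multiplication by a fixed element preserves it. So $\tau$ has weight $0$, and $B_t$ has order at most $t$ in each argument.
\end{proof}

\subsection{Sharpness of the exponent}

\begin{theorem}\label{sharp}
Let $*$ be any natural star-product on a supermanifold. Suppose that the Poisson tensor of the underlying manifold does not vanish at $o$. Then for every $s\ge1$ there are germs $f,g$ of class $s$ and $\epsilon>0$ such that $|B_t(f,g)(o)|\ge\epsilon^t\,t!^{2s-1}$ for infinitely many $t$.
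\end{theorem}
\begin{proof}
Let $b_t(\xi,\eta)$ be the symbol of bidegree $(t,t)$ of $B_t$ at $o$, restricted to even covectors, and put $b=\sum b_t$. The terms of highest order in the associativity condition give
\[
b(\xi,\eta)\,b(\xi+\eta,\zeta)=b(\xi,\eta+\zeta)\,b(\eta,\zeta).
\]
The part linear in $\xi$ reads $\xi\cdot\p_\eta b(\eta,\zeta)=b_1(\xi,\zeta)b(\eta,\zeta)$. Putting $\xi=\eta$ we find $b_t=b_1^t/t!$. By assumption $b_1(\xi,\eta)\ne0$ for some real $\xi,\eta$.

Centre the coordinates at $o$. Then $B_t(e^{ih\xi x},e^{ih\eta x})(o)$ is a polynomial of degree $2t$ in $h$ with leading coefficient $\pm b_1(\xi,\eta)^t/t!$. By Chebyshev's inequality for monic polynomials, its modulus is at least $(t^s/4)^{2t}|b_1(\xi,\eta)|^t/t!$ somewhere in $0\le h\le t^s$.

Consider the Banach space of functions of the even coordinates on a small ball with the norm $\sup_{o'}|f|_{o',1}$. For these $h$ the two exponentials have norm at most $e^{Ct}$. So the bilinear form $B_t(\cdot,\cdot)(o)$ has norm at least $(2\epsilon)^tt!^{2s-1}$ for some $\epsilon>0$. The Banach--Steinhaus theorem gives $f$ and $g$.
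\end{proof}

\noindent{\bf Remark:} The case $s=1$ of Theorem \ref{rothstein} applies to every smooth $(M,\omega,E,q)$ if the two connections are suitably chosen. Indeed, $M$ has an analytic structure in which $\omega$ is analytic \cite{KL}. By \cite{Gra} there is an analytic torsion-free connection, from which the usual formula produces a symplectic one. The positive and negative parts of $(E,q)$ can be pulled back from Grassmannians by analytic maps, together with their metrics and connections.

\section{Arbitrary super-Poisson brackets}

We first reformulate the case $s=1$. For a complex neighbourhood $U$ let $\|f\|_U$ be the sum of the sup norms of the coefficients of $f$ with respect to the odd coordinates. Call a series $T=\sum\la^tT_t$ of $p$-differential operators \emph{analytic} if $T_t$ has total order at most $2t$ and every point has complex neighbourhoods $U'\Subset U$ with
\[
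\|T_t(f_1,\dots,f_p)\|_{U'}\le C^{1+t}\,t!\,\|f_1\|_U\cdots\|f_p\|_U .
\]
Equivalently, the coefficient of $\p^{\alpha_1}\otimes\dots\otimes\p^{\alpha_p}$ in $T_t$ is bounded by $C^{1+t}t!/\prod|\alpha_j|!$ on a fixed complex neighbourhood. To see this, test on monomials in one direction and use Cauchy's inequalities in the other. Hence $U$ may be taken arbitrarily small, and compositions of analytic series are analytic.

A star-product is of class $1$ if and only if it is natural and analytic in this sense. For $p=0$ we obtain the \emph{analytic symbols}. A series $w$ with analytic coefficients is an analytic symbol if and only if $\N(w)$ converges near $u=0$, locally uniformly in $o$. So for $s=1$ analytic symbols can serve as data. If such a datum is divisible by $\la$, then $\N(w)\ll\ka^4A$.

\subsection{The formal construction}

Kontsevich \cite{Kon} defines maps $U_p=\sum_\Gamma w_\Gamma U_\Gamma$ from $p$-tuples of multivector fields on a vector space to multidifferential operators. A graph $\Gamma$ has $p\ge1$ aerial vertices carrying the multivector fields, $m$ ground vertices carrying the arguments, and $e=2p+m-2$ labelled edges. From a vertex with a $k$-vector start $k$ edges, which end at $k$ \emph{distinct other} vertices. To form $U_\Gamma$ one puts an index on each edge, lets the edge differentiate the object at its end, multiplies, and sums over the indices. Up to a factor of modulus at most one,
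\[
w_\Gamma=(2\pi)^{-e}\int\bigwedge_{\text{edges }\zeta\to\zeta'}d\arg\frac{\zeta'-\zeta}{\zeta'-\bar\zeta}.
\]
The aerial points run over the upper half plane, the first being fixed at $i$, and the ground points run over the real line in increasing order. We use two results of \cite{Kon}.
\begin{description}
\item[(K1)] The $U_p$ form an $L_\infty$-morphism to the Hochschild complex, and $U_1$ is the antisymmetrization map. Thus if $\mu$ fails the Maurer--Cartan equation by $\chi$, then $\sum U_p(\mu^p)/p!$ fails it by $\sum U_{p+1}(\chi,\mu^p)/p!$.
\item[(K2)] The $U_p$ are equivariant under linear maps. For $p\ge2$ they vanish if one argument is a linear vector field. Moreover $U_2$ vanishes on pairs of vector fields.
\end{description}
These are identities between the weights, in which the dimension does not occur. They remain true with odd variables; see the appendix of \cite{CF}.

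Let $\M$ be a supermanifold of class $s$ with an even connection of class $s$ in its tangent bundle. In the real case such a connection always exists: use a partition of unity if $s>1$, and Cartan's Theorem B with \cite{Gra} if $s=1$. In the complex case we assume until Section 4 that one exists, as it does over a Stein manifold. From now on the $x^a$ are all the coordinates of $\M$, even and odd. The exponential map $\varphi(x,y)=x+y+O(y^2)$ and its inverse in $y$ are of class $s$ \cite{Kom}. The condition $(d+\A)\varphi^*f=0$ for all functions $f$ on $\M$ defines a flat connection with values in vector fields on the fibre, of the form
\[
\A=-\delta+y^b\A^a_b\,\p_{y^a}.
\]
The geometric data are the components of $\A$, the $\A^a_b$, and the components of $\varphi^*\p_{x^a}$.

Let $\pi=\sum\la^k\pi_k$ be an even formal bivector field, and let $\varpi=\varphi^*\pi$ be the corresponding bivector field on the fibres. We call $\pi$ a \emph{Poisson series} if $[\pi,\pi]=0$.

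For later use we allow the connection and $\pi$ to depend on additional even base variables $z$. If there is only one, we also allow a term $\xi$, equal to $dz$ times an even formal vector field divisible by $\la$. Otherwise $\xi=0$. The element $\mu=\A+\varphi^*\xi+i\la\varpi$ satisfies the Maurer--Cartan equation if and only if
\begin{equation}\label{mc}
\la^2[\pi,\pi]=0,\qquad\la\,(d_z\pi+[\xi,\pi])=0 .
\end{equation}
As in \cite{CFT} we apply the $U_p$ to $\mu$ fibrewise and sort the result by form degree. This gives a product $v\circ w=vw+\frac{i\la}2\varpi(dv,dw)+\cdots$ on $\W$, an operator
\[
\D=d+\A+\varphi^*\xi+\D_+,
\]
and a two-form $F$. The terms of $\circ$, $\D_+$, $F$ with $n$ factors $\varpi$ are $(i\la)^n/n!$ times sums over graphs with $n$ bivector vertices and $0$, $1$, $2$ vector vertices, respectively. By (K2) all three objects $\circ,\D,F$ are independent of the chart, and $n\ge1$ in $F$, as in $\D_+$.

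Give $y$ degree $1$ and $\la$ degree $2$. Neither $\circ$ nor $\D+\delta$ lowers this degree, and $\delta^{-1}$ raises it. So iteration solves
\begin{equation}\label{rec}
\gamma=\delta^{-1}\big(F+(\D+\delta)\gamma+\gamma\circ\gamma\big),\qquad
\tau\phi=\phi+\delta^{-1}(\D_\gamma+\delta)\tau\phi,
\end{equation}
where $\D_\gamma=\D+\ad\,\gamma$. Put $\phi*_\pi\psi=\sigma(\tau\phi\circ\tau\psi)$. Write $\D_\gamma=\D_x+\D_z$ for the parts with $dx$ and with $dz$. All these definitions make sense without (\ref{mc}).

\begin{prop}\label{formal}
Assume (\ref{mc}). Then the following holds.
\begin{enumerate}
\item For each $z$, $*_\pi$ is a natural star-product for $\pi_0$, and $\tau$ is an algebra isomorphism onto the kernel of $\D_x$ in $\W$.
\item We have $\D_z\tau=\tau\nabla^z$, where $\nabla^z=d_z+\sum_{n\ge1}\la^n\mathsf L_n$ is a derivation of the family $*_\pi$, and $\mathsf L_n$ is a differential operator in $x$ of order at most $n+1$.
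\item There is a two-form $b=O(\la)$ in $z$ with $(\nabla^z)^2=\ad\,b$ and $\nabla^zb=0$.
\end{enumerate}
If (\ref{mc}) holds modulo $\la^k$, then so do these statements.
\end{prop}
\begin{proof}
By (K1), $\circ$ is associative, $\D$ is a derivation, $\D^2=\ad\,F$ and $\D F=0$. Put $F_\gamma=F+\D\gamma+\gamma\circ\gamma$. Then $\D_\gamma^2=\ad\,F_\gamma$ and $\D_\gamma F_\gamma=0$, and (\ref{rec}) gives $\delta^{-1}F_\gamma=0$. By (\ref{hodge}),
\[
F_\gamma=\sigma F_\gamma+\delta^{-1}(\D_\gamma+\delta)F_\gamma .
\]
Iterating, we see that every term of $F_\gamma$ contains two factors $dz$. Hence $\D_x^2=0$, $[\D_x,\D_z]=0$ and $\D_xF_\gamma=\D_zF_\gamma=0$.

The form $v=\D_x\tau\phi$ satisfies $\delta^{-1}v=0$ and $\D_xv=0$. So $v=\delta^{-1}(\D_x+\delta)v$, which forces $v=0$. Conversely, every $w\in\W$ killed by $\D_x$ solves (\ref{rec}) with $\phi=\sigma w$. We can thus transport $\circ$, $\D_z$ and $F_\gamma$ by $\sigma$, and we put $b=\sigma F_\gamma$.

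Since $\gamma=O(\la)$, we have $\tau=\varphi^*+O(\la)$. Together with $\sigma\tau=1$ this gives the terms of lowest order. The bounds on the orders follow by the weight argument of Theorem \ref{rothstein}, because $\la^n$ comes with at most $n$ derivatives of each argument in $\circ$, and with at most $n+1$ in $\D$.
\end{proof}

\subsection{Estimates for the sums over graphs}

The first part of the next lemma, with its proof, goes back to Andler, Dvorsky and Sahi \cite{ADS}.

\begin{lemma}\label{weights}
We have $|w_\Gamma|\le2^e$. The weight vanishes if a ground vertex has no edge, or if $p\ge2$ and an aerial vertex lies on only one edge.
\end{lemma}
\begin{proof}
The angles define a map to an $e$-dimensional torus. Prescribing the value $\vartheta$ for one angle implies the quadratic equation $\mathrm{Im}\big(e^{-i\vartheta}(\zeta'-\zeta)(\bar\zeta'-\zeta)\big)=0$. By B\'ezout's theorem a regular value has at most $2^e$ preimages, and the area formula gives the bound. In the two other cases, $e$ (respectively $e-1$) of the one-forms come from the space obtained by forgetting that vertex, which has dimension $e-1$ (respectively $e-2$).
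\end{proof}

\begin{lemma}\label{graphs}
Let $A$ majorize the geometric data. Let $P$ be a series with $A\ll P$, $\N(\varpi)\ll P$ and $\N(\varphi^*\xi)\ll\ka P$. Put $H=\sum_n(c\ka^2P)^n$, $V=\N(v)$, $W=\N(w)$. Then, whether or not (\ref{mc}) holds:
\begin{enumerate}
\item $\N(v\circ w)\ll cHVW$.
\item $\N\big((i\la)^{-1}[v,w]-\varpi(dv,dw)\big)\ll cP^2HV'W'$.
\item $\N(\D_+w)\ll c\ka P^2HW'$ and $\N((\D+\delta)w)\ll cP^2HW'$.
\item $\N(F)\ll c\,(P^2HA')'$.
\item If $[P]\le B$ and $\ka$ is small in terms of $B$, then $[H]\le2$, $[u\N(\gamma)]=O(\ka)$ and $[\N(\tau\phi)]\le2[\N(\phi)]$. The implied constant depends only on $B$ and $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the number $n$ of bivector vertices and the indices on the edges. A graph is then determined by the map sending each edge to its end, and we want to apply Lemma \ref{key}.3 to the sum over these maps. If necessary we first \emph{remove} one or two edges, that is, we absorb their derivatives into the factors by Lemma \ref{key}.1. The choices of the indices and of the labels of the removed edges, together with the weights, cost at most $c^{n+1}$.

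1. There are $2n$ edges, and at most $n$ of them end at any one vertex.

2. Here $n\ge2$. By Lemma \ref{weights} we can remove an edge ending at $v$ and one ending at $w$. Of the other $2n-2$ edges, at most $n-1$ end at any one vertex. Using $n-1$ in place of $n$, we obtain $c^{n+1}\ka^{2n-4}P^nV'W'$.

3. In $\D_+$ remove an edge ending at $w$. There are $n+1$ aerial vertices, so at most $n$ of the other $2n$ edges end at any one vertex. We obtain $c^{n+1}\ka^{2n-1}P^{n+1}W'$. The rest of $\D+\delta$ is $d+y^b\A_b^a\p_{y^a}+\varphi^*\xi$, which contributes $cPW'$.

4. As $dz\wedge dz=0$, one of the two vector vertices carries $\A$. By Lemma \ref{weights} we can remove an edge ending there. Now $2n+1$ edges remain. Every vertex receives at most $n+1$ of them, and at most one vertex receives that many. Remove an edge ending at a vertex which receives the most. Summing over its possible ends, we obtain $c^{n+1}\ka^{2n-2}(P^{n+1}A')'$.

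5. By the above and Lemma \ref{key}.2, $G=u\N(\gamma)$ satisfies
\[
G\ll c\ka P^2H\,(uA'+G+G^2).
\]
Induction over the iterates gives $[G]\le1$, and then $[G]=O(\ka)$. The operator $S=\delta^{-1}(\D_\gamma+\delta)$ satisfies $\N(Sw)\ll\Theta W$ with $\Theta=c\ka P^2H(1+G)$, and $[\Theta]\le1/2$ for small $\ka$.
\end{proof}

\begin{theorem}\label{poisson}
Let $\M$ be as above.
\begin{enumerate}
\item For every even super-Poisson bracket $\pi$ of class $s$ on $\M$, the star-product $*_\pi$ is of class $s$.
\item Let $s=1$, and let $\pi$ and $\xi$ be analytic symbols satisfying (\ref{mc}). Then $*_\pi$, $\sum\la^n\mathsf L_n$ and $b$ are analytic, locally uniformly in $z$.
\end{enumerate}
\end{theorem}
\begin{proof}
Include $\varpi$ and $\varphi^*\xi$ among the data and take $P=A$. Parts 1 and 5 of Lemma \ref{graphs} give $[\N(\phi*_\pi\psi)]\le c|\phi|_{o,\rho}|\psi|_{o,\rho}$ for every $L$. This implies (\ref{main}) as in Theorem \ref{rothstein}. For $s=1$, parts 1, 3 and 4 then give convergent majorants for $\sigma\D_z\tau\phi$ and $\sigma F_\gamma$.
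\end{proof}

\begin{cor}
Let $*$ be an analytic star-product, for instance one of those just constructed.
\begin{enumerate}
\item The Borel transformation $\sum\la^kf_k\mapsto\sum\zeta^kf_k/k!$ turns $*$ into an associative product on the germs of analytic functions of $(x,\zeta)$ along $\zeta=0$.
\item Let $\phi,\psi,\chi$ be analytic near a compact set $K$. For small $\epsilon>0$ their associator for the finite sum $\sum_{t\le\epsilon/\hbar}\hbar^tB_t$ is $O(e^{-\epsilon/\hbar})$ on $K$ as $\hbar\to0^+$.
\end{enumerate}
\end{cor}
\begin{proof}
1. These germs are the Borel transforms of the analytic symbols.

2. The terms $\hbar^{t+t'}B_t(B_{t'}(\phi,\psi),\chi)$, and those with the other bracketing, are bounded by $C(C\hbar)^{t+t'}t!\,t'!\le C(C\epsilon)^{t+t'}$. Those with $t+t'\le\epsilon/\hbar$ cancel. Take $C\epsilon\le e^{-2}$.
\end{proof}

\section{The classification of analytic star-products}

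From now on $s=1$. An \emph{equivalence} is an even series $T=1+O(\la)$ of differential operators. It is called analytic if $T$ and $T^{-1}$ are. Two star-products are \emph{analytically equivalent} if an analytic equivalence intertwines them. Two Poisson series are analytically equivalent if they are related by an analytic equivalence which is an automorphism of the undeformed product.

\subsection{Operators of low order}

\begin{lemma}\label{low}
\begin{enumerate}
\item Let $S(z)=\sum_{n\ge1}\la^nS_n(z)$ be continuous in $z\in[0,1]$ and uniformly analytic, with $S_n$ of order at most $n+1$. Then the solution operator of $\dot f=S(z)f$ is an analytic equivalence. If $S_n$ has order at most $n$, then $(1+S)^{-1}$ is analytic.
\item Let $m_a=y^a+O(\la)$ be analytic series of differential operators in the fibre variables near $y=0$, whose coefficients of $\la^n$ have order at most $n$. For a word $I=(a_1,\dots,a_l)$ put $m_I=m_{a_1}\cdots m_{a_l}$. Then every $w\in\W$ has an expansion
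\[
w=\sum_Im_I(1)\,c_I(w).
\]
Here $c_I$ is linear over $\la$ and over functions of $x$, and $c_I(w)$ is independent of $y$. The coefficient of $\la^k$ in $c_I(y^\beta)$ vanishes for $|\beta|>2k+l$, and that in $\sigma m_I(1)$ vanishes for $l>2k$. Both are bounded by $C^{1+k+l}k!$ on a fixed complex neighbourhood. A bound of the same form holds for $c_I(w)$ if $w$ is an analytic symbol.
\end{enumerate}
\end{lemma}
\begin{proof}
In part 1 use the variables $y=x-o$. For $f=\sum f_{k\beta}\la^ky^\beta$ and $L\ge1$ put
\[
|f|_L=\sum_{2k+|\beta|\le L}\|f_{k\beta}\|\,(\nu/L)^k\epsilon^{|\beta|},
\]
where $\epsilon$ is small and fixed. Let $S=\sum_{n\ge1}\la^nS_n$ be analytic, with $S_n$ of order at most $n+j$ and $j\in\{0,1\}$. It does not lower the degree $2k+|\beta|$, and only $n\le L$ matters. On polynomials of degree at most $L$, the operator $\p^\beta$ has norm at most $(L/\epsilon)^{|\beta|}$. Its coefficient in $S_n$ has norm at most $C^nn!/|\beta|!\le C^nL^{n+j-|\beta|}$. Hence, for small $\nu$,
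\begin{equation}\label{crude}
|Sf|_L\le C\nu L^j\,|f|_L ,
\end{equation}
with $C$ independent of $\nu$ and $L$.

1. By (\ref{crude}), the solution operator and its inverse have norm at most $e^{C\nu L}$. For $j=0$ the operator $(1+S)^{-1}$ has norm at most $2$. In each case the coefficient of $\la^t$ has order at most $2t$. Let $L$ be $2t$ plus the number of variables, and use $L^t\le e^Lt!$.

2. Write $w=\sigma w+\sum y^a\Delta_aw$, where $\Delta_a$ selects the ordered monomials beginning with $y^a$ and deletes this factor. Put $J=(1+\sum(m_a-y^a)\Delta_a)^{-1}$. Then $w=\sigma Jw+\sum m_a\Delta_aJw$. Each $m_a$ raises the degree, so iterating this identity gives the expansion, with
\[
c_I=\sigma J\Delta_{a_l}J\cdots\Delta_{a_1}J .
\]
The operator $J$ does not lower the degree and $\Delta_a$ lowers it by one. This gives the vanishing statements. It also allows us to discard all terms of degree above $L=2k+l+1$ when we compute the coefficient of $\la^k$. Then $\Delta_a$ has norm at most $1/\epsilon$.By (\ref{crude}), $J$ and $m_a$ have norm at most $2$ if $\nu$ is small. The bounds follow from $L^k\le e^Lk!$. For an analytic symbol, sum over the finitely many monomials which contribute.
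\end{proof}

\subsection{The classification}

Let $\ell^a(x,x')$ be the components of the solution $y$ of $\varphi(x,y)=x'$. Operators will act on the variable $x'$, and a bar $|$ denotes restriction to $x'=x$. Applying a vector field to $\ell$ and restricting gives back its components. The condition $T\ell|=v$, for a formal vector field $v$, is independent of the chart.

The next lemma is a normalized form of Kontsevich's formal classification. We use the Hochschild--Kostant--Rosenberg theorem in degree two (see \cite{CF} for the graded case): a bidifferential cocycle vanishing on constants is locally a bivector field plus the coboundary of a differential operator, and this operator is unique up to a vector field.

\begin{lemma}\label{normal}
Let $\star$ be a star-product with analytic coefficients, and let $v=O(\la)$ be an even formal vector field with analytic coefficients. There are a unique Poisson series $\pi$ and a unique equivalence $T$ from $\star$ to $*_\pi$ with $T\ell|=v$. Their coefficients are analytic. If $v$ is replaced by $zv$, they are polynomials in $z$.
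\end{lemma}
\begin{proof}
Suppose that $[\pi,\pi]=O(\la^t)$, and that $T$ is an equivalence from $\star$ to $*_\pi$ with $T\ell|=v$ modulo $\la^{t+1}$. For $t=0$ take $\pi=0$ and $T=1$. By Proposition \ref{formal}, $*_\pi$ is associative modulo $\la^{t+2}$. So the discrepancy at order $t+1$ is a cocycle.

Adding $\la^t\pi_t$ to $\pi$ changes $*_\pi$ by $\frac i2\la^{t+1}\pi_t+O(\la^{t+2})$. Therefore unique corrections $\la^t\pi_t$ and $\la^{t+1}T_{t+1}$ remove the discrepancy and restore the normalization. By uniqueness they are globally defined.

Now $\tau T$ identifies jets of functions with $\W$ and is multiplicative modulo $\la^{t+2}$. So $\circ$ agrees modulo $\la^{t+2}$ with an associative product, and the coefficient of $\la^{t+2}$ in its associator is a coboundary. By (K1), it is also a nonzero multiple of the coefficient of $\la^t$ in $[\varpi,\varpi]$. An antisymmetric coboundary vanishes, so $[\pi,\pi]=O(\la^{t+1})$.
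\end{proof}

\begin{prop}\label{apriori}
If $\star$ is an analytic star-product and $v$ is an analytic symbol, then $\pi$ is an analytic symbol and $T$ is an analytic equivalence. For $zv$ the bounds are locally uniform in $z\in\mathbb C$.
\end{prop}
\begin{proof}
For a formal series $h(x,x')$ along the diagonal put $\tilde\tau h=(\tau Th)|$. This is an isomorphism from $\star$ to $(\W,\circ)$, and it is linear over functions of $x$. Each coefficient of $\tilde\tau h$ depends on finitely many coefficients of $h$. Since $\D_\gamma\tau=0$, we have $\D_\gamma\tilde\tau h=\tilde\tau d_xh$. Put
\[
X^a=\tilde\tau\ell^a=y^a+Z^a,\qquad X^I=X^{a_1}\circ(X^{a_2}\circ(\cdots X^{a_l})).
\]
Then $Z=O(\la)$ and $\sigma Z=v$.

Apply Lemma \ref{low}.2 in the variables $y=\ell(x,x')$, with $m_a=\ell^a\star$. Let $p_I^{ab}$ and $g_I^a$ be the expansion coefficients of the analytic symbols $(i\la)^{-1}[\ell^a,\ell^b]_\star$ and $d_x\ell^a+dx^a$. Note that $g_\emptyset=O(\la)$, because $d_x\ell|=-dx$. Applying $\tilde\tau$ to the two expansions and using (\ref{hodge}), we find
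\begin{align}
Z&=v+\delta^{-1}\Big((\D_\gamma+\delta)X-\sum_IX^Ig_I\Big),\label{eqZ}\\
\varpi^{ab}&=\sum_IX^Ip_I^{ab}-\big(\varpi(dX^a,dX^b)-\varpi^{ab}\big)\nonumber\\
&\qquad-\big((i\la)^{-1}[X^a,X^b]-\varpi(dX^a,dX^b)\big).\label{eqP}
\end{align}

Fix a compact set. Choose $\rho$ and $C$ so large that $[\N(p_I)]$ and $[\N(g_I)]$ are at most $C^{1+l}$ for all $\ka$, and that $[\N(v)']$ and $[\N(g_\emptyset)]$ are $O(\ka^4)$. Let $\varpi_{<k}$ be the truncation of $\varpi$ modulo $\la^k$. We show by induction on $k$ that
\[
[\N(\varpi_{<k})]\le C+1
\]
for one small $\ka$. The implied constants below do not depend on $k$.

Replace $\varpi$ by $\varpi_{<k}$ in the definitions of $\circ,\D,F$. Solve (\ref{rec}) and then (\ref{eqZ}) by iteration. This does not change $\gamma$ and $Z$ modulo $\la^{k+1}$. Lemma \ref{graphs} applies with $P=A+\N(\varpi_{<k})$.

Put $Y=\ka^{-1}\N(Z)'$. If $[Y]\le1$ for an iterate, then
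\[
[\N(X)']\le2\ka,\qquad \N(X)\ll u\N(X)',\qquad[\N(X^I)]\le(c\ka)^l .
\]
So the expression under $\delta^{-1}$ in (\ref{eqZ}) has $[\N]=O(\ka)$. By Lemma \ref{key}.2, the next iterate has $[Y]=O(\ka)$. For small $\ka$ this therefore holds for all iterates and for the solution.

Now substitute into the right side of (\ref{eqP}). Its three terms have $[\N]$ at most $C+O(\ka)$, $O(\ka)$ and $O(\ka^2)$, the last by Lemma \ref{graphs}.2. In each of them $\varpi$ is accompanied by a factor $\la$ or by a derivative of $Z=O(\la)$. So their sum equals the true $\varpi$ modulo $\la^{k+1}$. This completes the induction.

Thus $\varpi$, $\pi=\sigma\varpi$ and $X$ are analytic symbols. Let $\tilde c_I$ be the expansion coefficients for the operators $\tilde m_a=X^a\circ$. Then
\[
Tf=\sum_I\sigma\tilde m_I(1)\,c_I(\varphi^*f),\qquad
T^{-1}f=\sum_I\sigma m_I(1)\,\tilde c_I(\tau f).
\]
Only words of length at most $2t$ contribute to the coefficient of $\la^t$. By Lemma \ref{low}.2 and the bounds on $\tau$, this coefficient has order at most $2t$ and is bounded by $C^{1+t}t!\,\|f\|_U$, with a new constant $C$.
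\end{proof}

\begin{theorem}\label{class}
Let $\M$ be a real analytic supermanifold, or a complex one with a holomorphic connection. Then $\pi\mapsto*_\pi$ induces a bijection between
\begin{enumerate}
\item the Poisson series which are analytic symbols, up to analytic equivalence, and
\item the analytic star-products, up to analytic equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
The star-product $*_\pi$ is analytic by Theorem \ref{poisson}. Surjectivity is Proposition \ref{apriori} with $v=0$.

\emph{The map is well defined.} Let the analytic automorphism $g$ carry $\pi'$ to $\pi''$, and put $v=g\ell|$. The automorphisms $g_zf=(\varphi^*f)(x,zv)$ join $1$ to $g$, by Taylor's formula. They are analytic, and their coefficients of $\la^n$ have order at most $n$. So their inverses are analytic by Lemma \ref{low}.1.

Let $\pi$ be the image of $\pi'$ under $g_z$, and put $\xi=-(d_zg_z)g_z^{-1}$. These are analytic symbols satisfying (\ref{mc}). Parallel transport for $\nabla^z$ intertwines $*_{\pi'}$ and $*_{\pi''}$. It is analytic by Theorem \ref{poisson} and Lemma \ref{low}.1.

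\emph{The map is injective.} Let $S$ be an analytic equivalence from $*_{\pi'}$ to $*_{\pi''}$, and put $v=S\ell|$. Apply Proposition \ref{apriori} to $\star=*_{\pi'}$ and $zv$. We obtain families $\pi$, $T$ and $X=y+Z$ which are analytic in $(x,z)$. By uniqueness $\pi$ equals $\pi'$ at $z=0$ and $\pi''$ at $z=1$.

Define $\xi$ by the equation $\sigma\D_zX=0$, that is,
\begin{equation}\label{eqxi}
\xi=-v\,dz-\sigma\big((\varphi^*\xi)Z+\D_+X+[\gamma,X]\big).
\end{equation}
This equation is independent of the chart. Its right side modulo $\la^{k+1}$ depends only on $\xi_{<k}$, so it has a unique solution, and $\xi=O(\la)$.

We show that $\xi$ is an analytic symbol. Count $\varpi$, $v$ and $Z$ among the data; the last two are divisible by $\la$. Suppose that $[\N(\varphi^*\xi_{<k})]\le\ka$, and apply Lemma \ref{graphs} with $P=A+\ka^{-1}\N(\varphi^*\xi_{<k})$. Since $[\N(X)']=O(\ka)$, parts 1, 3 and 5 of that lemma bound the right side of (\ref{eqxi}), and we get $[\N(\xi_{<k+1})]=O(\ka^2)$. Part 5 for the zero bracket gives $[\N(\varphi^*f)]\le2[\N(f)]$. Hence $[\N(\varphi^*\xi_{<k+1})]=O(\ka^2)\le\ka$, and the induction closes.

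It remains to prove (\ref{mc}). Suppose that $d_z\pi+[\xi,\pi]=O(\la^t)$. Then Proposition \ref{formal} holds modulo $\la^{t+1}$. So $S'=\nabla^z-Td_zT^{-1}$ is a derivation of $*_\pi$ modulo $\la^{t+1}$, and $S'T\ell|=\sigma\D_zX=0$. A nonzero lowest term of $S'$ of order at most $t$ would be a vector field annihilating $\ell$ on the diagonal, which is impossible.

Consequently $\D_z$ agrees modulo $\la^{t+1}$ with $\tilde\tau d_z\tilde\tau^{-1}$, which is an exact derivation of $\circ$. The failure of the Leibniz rule for $\D_z$ at order $t+1$ is thus a coboundary. By (K1) it is a nonzero multiple of the coefficient of $\la^t$ in the bivector field $\varphi^*(d_z\pi+[\xi,\pi])$. This coefficient therefore vanishes, and (\ref{mc}) follows by induction.

Parallel transport for $d_z+\xi$ is now an automorphism carrying $\pi'$ to $\pi''$. It is analytic by Lemma \ref{low}.1.
\end{proof}

\section{Complex supermanifolds without a connection}

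On a general complex manifold one glues local star-products up to inner automorphisms. The data in the following theorem are what defines an algebroid \cite{Kas,PS}. The use of simplices of connections is familiar from the formal theory \cite{Kon2,Yek}.

\begin{theorem}\label{stack}
Let $\M$ be any complex supermanifold with an even holomorphic super-Poisson bracket, and let $(U_i)$ be a cover by charts. Then there are analytic star-products $*_i$ for this bracket on $U_i$, analytic equivalences $T_{ij}=T_{ji}^{-1}$ from $*_j$ to $*_i$, and even invertible analytic symbols $a_{ijk}=1+O(\la)$, such that on the overlaps
\[
T_{ij}T_{jk}=\mathrm{Ad}(a_{ijk})\,T_{ik},\qquad
a_{ijk}*_ia_{ikl}=T_{ij}(a_{jkl})*_ia_{ijl}.
\]
\end{theorem}
\begin{proof}
Let $\nabla_i$ be the flat connection of the $i$-th chart. On each finite intersection use the family of connections $\sum z_i\nabla_i$ with $\sum z_i=1$, and take $\xi=0$. Section 2 gives a family of star-products over the simplex, together with $\nabla^z$ and $b$. They are analytic and compatible with restriction to faces. Let $*_i$ be the product at the vertex $i$, and let $T_{ij}$ be parallel transport along the edge. It is analytic by Lemma \ref{low}.1.

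On each simplex there is a one-form $\vartheta=O(\la)$, with values in analytic symbols, such that
\begin{equation}\label{flat}
b+\nabla^z\vartheta+\vartheta*\vartheta=0 .
\end{equation}
Indeed, trivialize the family by parallel transport along the rays from a vertex; this is again analytic. Let $\mathsf e$ be the radial vector field, and let $-\vartheta$ be the Poincar\'e homotopy applied to $b$. Then $\iota_{\mathsf e}$ kills both $\vartheta$ and the left side $b'$ of (\ref{flat}). Since $(\nabla^z+\ad\,\vartheta)b'=0$, the Lie derivative of the two-form $b'$ along $\mathsf e$ vanishes. Hence $b'=0$.

Define $a_{ijk}$ by transporting $1$ around the loop $i\to k\to j\to i$ with the connection $f\mapsto\nabla^zf-f*\vartheta$. It is an analytic symbol by Lemma \ref{low}.1.

The connection $\hat\nabla=\nabla^z+\ad\,\vartheta$ is flat. In the trivialization which it defines, $\nabla^z$ becomes $d_z-\ad\,\vartheta$, and the connection just used becomes $f\mapsto d_zf-\vartheta*f$. Its parallel transport from $j$ to $i$ is left multiplication by an element $g_{ij}=g_{ji}^{-1}$. So
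\[
T_{ij}=\mathrm{Ad}(g_{ij}),\qquad a_{ijk}=g_{ij}*g_{jk}*g_{ki}=a_{ikj}^{-1}.
\]
Both identities of the theorem follow, provided that $a_{ijk}$ does not depend on $\vartheta$. For then one $\vartheta$ can be used on all faces of a tetrahedron.

If $\vartheta+\vartheta'$ is another solution of (\ref{flat}), then $\hat\nabla\vartheta'+\vartheta'*\vartheta'=0$. So there is an invertible $h$ on the simplex with $\hat\nabla h=h*\vartheta'$ and $h=1$ at the vertex $i$. The map $f\mapsto f*h$ intertwines the two connections which define $a_{ijk}$, and it is the identity at $i$. Hence they give the same element.
\end{proof}

\noindent{\bf Remarks:}
\begin{enumerate}
\item All the results include ordinary Poisson manifolds. For $E=0$, Theorem \ref{rothstein} is a statement about Fedosov's original star-product.
\item Naturality is a hypothesis in Theorem \ref{sharp}, and it is part of the definition of the star-products classified in Theorem \ref{class}. I do not know whether it can be dropped in either place.
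\item The Borel transforms are shown to converge near $\zeta=0$. Nothing is claimed about their analytic continuation.
\end{enumerate}

\end{document}
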